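# Classification of the charged local fields of the Gaussian free field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an $\mathbb R^N$-valued log-correlated Gaussian field $X$ in dimension one or two, for instance the planar free field. We classify the random distributions that are local, translation covariant functions of $X$ and are multiplied by $e^{\alpha\cdot c}$ when a constant $c$ is added to $X$. No positivity, integrability, scale covariance or approximation scheme is assumed. If $\alpha\neq0$ lies in the diffuse phase or on its boundary with the glassy phase, every such field is a differential operator applied to the complex multiplicative chaos. For all other $\alpha\ne0$ it vanishes, and for $\alpha=0$ it is affine in $X$. In particular, the chaoses on the phase boundary are, up to total derivatives, all the charged area forms of two-dimensional string theory.

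**Key words or phrases:** complex multiplicative chaos, Gaussian free field, local fields, boundary case, vertex operators.

## 1 Introduction

### 1.1 The model and main results

We consider a log-correlated field on $\mathbb R^d$ with values in $\mathbb R^N$. Fix a smooth radial function $\rho\ge0$ supported in $B(0,1/200)$, with $\hat\rho\ge0$ and $\int\rho^2=1$. Let $W$ be an $\mathbb R^N$-valued white noise on $(0,\infty)\times\mathbb R^d$, and let $\mathcal F_t$ be generated by its scales $s\le t$. We set
$$X_t(x)=\sqrt{\ln 2}\int_0^t\!\!\int 2^{sd/2}\rho(2^s(x-y))\,W(ds,dy),\qquad X=\lim_{t\to\infty}X_t .$$
The coordinates of $X$ are independent. Near the diagonal, their covariance is $\ln\frac1{|x-y|}$ plus a smooth function.

When $d=2$, the whole-plane free field is, modulo constants, the sum of $X$ and an independent smooth field, which comes from the scales $s<0$. With a nondegenerate independent Gaussian additive constant, its law on bounded sets is equivalent to that of $X$. The results below therefore apply to it.

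For $\alpha=a+ib\in\mathbb C^N$ we write $\alpha^2=\alpha\cdot\alpha=|a|^2-|b|^2+2i\,a\cdot b$, and we define
$$w_t(x)=2^{-dt-\alpha^2t/2}e^{\alpha\cdot X_t(x)},\qquad M_t(dx)=2^{dt}w_t(x)\,dx .$$
The martingale $M_t$ is the continuous counterpart of the complex cascade of Madaule, Rhodes and Vargas [MRV]. It has the same three phases: diffuse (I), glassy (II) and noisy (III). Let
$$\mathcal E=\big\{|a|^2+|b|^2<d\big\}\ \cup\ \big\{|a|>\sqrt{d/2},\ |a|+|b|\le\sqrt{2d}\big\}.$$
This set consists of phase I, the boundary I/II studied in [MRV], and the real critical points. It contains neither the boundary I/III nor the triple points. For $\alpha\in\mathcal E$ we put $M^\alpha=\lim M_t$, except at the real critical points, where $M^\alpha=\lim(-\ln w_t)M_t$.

The phase diagram describes the behaviour of particular approximations. It does not say whether a better renormalization could define $e^{\alpha\cdot X}$ outside $\mathcal E$, or whether $X$ has other local observables. To ask these questions we use the following notions.

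**Definition.** Let $\Phi=\Phi_X$ be a complex random distribution that is a measurable function of $X$. It is a *local field of charge $\alpha$* if it satisfies the following three conditions.

- **(L)** For every open set $O$ and $f\in C_c^\infty(O)$, the variable $\Phi_X(f)$ is a.s. a function of $X|_O$.
- **(T)** For every $z\in\mathbb R^d$, a.s. $\Phi_{X(\cdot+z)}=\Phi_X(\cdot+z)$.
- **(C)** For every $c\in\mathbb R^N$, a.s. $\Phi_{X+c}=e^{\alpha\cdot c}\Phi_X$.

It is a *Weyl field* if moreover $\Phi_{X+g}=e^{\alpha\cdot g}\Phi_X$ a.s., for every smooth $g:\mathbb R^d\to\mathbb R^N$.

By (L), $\Phi_{X'}$ is well defined whenever the law of $X'$ on bounded sets is absolutely continuous with respect to that of $X$. This covers smooth shifts and dilations of $X$. The chaos gives examples.

**Proposition 1.1.** *For $\alpha\in\mathcal E$, the limit $M^\alpha$ exists almost surely and is a nonzero Weyl field of charge $\alpha$. It satisfies $M^\alpha_{X(r\cdot)}=r^{-\alpha^2/2}M^\alpha_X(r\cdot)$ for all $r>0$.*

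This is essentially known [Ka, DRSV, LRV, JSW, La1, La2]. We include a proof that covers all complex vectors $\alpha$. Our main results say that there are no other examples.

**Theorem 1.2.** *Let $d\in\{1,2\}$ and let $\Phi$ be a local field of charge $\alpha\in\mathbb C^N$.*

1. *If $\alpha\in\mathcal E\setminus\{0\}$, then $\Phi=P(\partial)M^\alpha$ for a deterministic polynomial $P$.*
2. *If $\alpha\notin\mathcal E$, then $\Phi=0$.*
3. *If $\alpha=0$, then $\Phi=c+\sum_{k=1}^NP_k(\partial)X^k$, for a constant $c$ and polynomials with $P_k(0)=0$.*

**Theorem 1.3.** *Let $d\ge1$. The Weyl fields of charge $\alpha$ are the constant multiples of $M^\alpha$ if $\alpha\in\mathcal E$. If $\alpha\notin\mathcal E$, the only one is $0$.*

The first consequence concerns arbitrary renormalization schemes.

**Corollary 1.4.** *Let $d\le2$ and $\varepsilon_k\to0$, and let $X^{(k)}$ be a mollification of $X$ at scale $\varepsilon_k$ by a compactly supported kernel. Let $F_k(x)$ be any measurable function of the restriction of $\nabla X(x+\cdot)$ to $B(0,\varepsilon_k)$. If $F_ke^{\alpha\cdot X^{(k)}}$ is locally integrable and converges in probability as a distribution, then its limit is one of the fields of Theorem 1.2.*

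Thus no such scheme has a nonzero limit in probability outside $\mathcal E$. Likewise, no scheme produces a nonlinear function of $\nabla X$, such as a stress tensor, as a random distribution determined by $X$.

For the second consequence, let $d=2$ and fix a background charge $\mathbf Q\in\mathbb R^N$. Call a local field an *area form* if it obeys the coordinate change rule of Liouville quantum gravity under dilations:
$$\Phi_{X(r\cdot)+\mathbf Q\ln r}=r^2\,\Phi_X(r\cdot),\qquad r>0 .$$
Call it *exact* if it is a sum of partial derivatives of local fields of the same charge.

**Corollary 1.5.**

1. *If $|\mathbf Q|<2$, every area form is exact.*
2. *If $|\mathbf Q|=2$, the non-exact area forms are the nonzero multiples of the fields $M^\alpha$ with $\alpha=(1-\frac{|b|}2)\mathbf Q+ib$, where $b\perp\mathbf Q$ and $|b|<1$.*
3. *If $N=1$ and $\mathbf Q\ge2$, they are the nonzero multiples of $M^\gamma$, where $\gamma\in(0,2]$ and $\mathbf Q=\frac2\gamma+\frac\gamma2$.*

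The first statement is the $c=1$ barrier. In the second, the parameters with $b\neq0$ lie on the boundary I/II. For $N=2$ they give the tachyon fields of [LRV], so that list is complete.

### 1.2 Related models and open problems

Shamov [Sh] characterized real chaos by the Weyl rule, among positive measures with $\sigma$-finite expectation and for general Gaussian fields. He left open the uniqueness problem without the expectation hypothesis. Theorem 1.3 settles it for translation covariant chaos over $X$, including the critical case, and extends it to complex distributions. For complex parameters, earlier results compare specific regularizations [JSW, La1, La2].

Bhatia, Gwynne and Sung [BGS] proved that for $N=1$ and $0<\mathbf Q<2$ there is no nonzero, locally finite, local and conformally covariant measure. They assume no definite charge, and they observe that $\Delta X$ is a covariant distribution. Their theorem covers complex measures but not distributions. The difference matters, because on the phase boundary the complex cascade has infinite variation [MRV].

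In relativistic field theory, the analogue of Theorem 1.2 is Epstein's description of the Borchers class of a free field [Ep], where all moments exist. Polynomial local fields of the discrete free field are classified in [ABK].

On trees, the corresponding question is to find the endogenous solutions of the smoothing equation, whose complex version is raised in [MRV]. It is treated in [AM, IM, MM]. We borrow from these works the use of truncated means along stopping lines. In our setting there is no branching equation to start from, neighbouring cubes interact, and the Weyl rule itself has to be derived.

We do not classify fields without a definite charge. The hypothesis $d\le2$ is used only in the last step of Section 5. Some restriction is needed, because for $d\ge5$ the Wick square of $\nabla X$ is a local field of charge $0$.

## 2 Proof of the main results

We first fix notations. We then prove the theorems from auxiliary results, which are established in Sections 3 to 6.

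### 2.1 Convention on notations

Positive constants $C,c$ may change from line to line. They never depend on a generation $n$ or a level $u$. We set $\tau(z)=z\mathbf 1_{|z|\le1}$ and $Q_0=[0,1]^d$.

We use the following standard facts [Bo] about a centered Gaussian vector $Z$ with Cameron–Martin space $H$.

- **(G1)** For $g\in H$, the law of $Z+g$ is equivalent to that of $Z$, and the density is at $L^2$ distance $(e^{\|g\|^2}-1)^{1/2}$ from $1$. For measurable $F$, the variable $F(Z+g)$ is continuous in probability in $g\in H$.
- **(G2)** A variable invariant under the shifts by a subspace of $H$ is a function of the Gaussian variables orthogonal to that subspace. It is constant if the subspace is dense.
- **(G3)** Let $U$ be a centered Gaussian vector whose Cameron–Martin norm is at least twice that of $Z$. Then one can realize $Z=Z^0+U$, where $Z^0$ is independent of $U$ and has Cameron–Martin space $H$.

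Let $\xi_i$ be independent, and put $s=\sum_i\mathbb E[1\wedge|\xi_i|^2]$. Then
$$c(1\wedge s)\le\mathbb E\Big[1\wedge\sum|\xi_i|^2\Big]\le1\wedge s,\qquad \mathbb E\Big[1\wedge\Big|\sum\xi_i\Big|^2\Big]\ge c(1\wedge s)\ \text{ if the $\xi_i$ are symmetric.}\tag{2.1}$$
The first lower bound follows from $1\wedge y\ge1-e^{-y}$. The second follows from it by the Khintchine and Paley–Zygmund inequalities.

Finally, for a function $F$ of $W$, let $V_n(F)=\inf_{z\in\mathbb C}\mathbb E[1\wedge|F-z|^2\mid\mathcal F_n]$. Approximating $F$ by $\mathcal F_m$-measurable variables and using Lévy's theorem, we see that $V_n(F)\to0$ a.s. If $F'$ has the same law as $F$ given $\mathcal F_n$, then
$$\mathbb E[1\wedge|F-F'|^2\mid\mathcal F_n]\le4V_n(F).\tag{2.2}$$

### 2.2 Notations

The spectral density of $X$ is comparable to $(1+|\xi|)^{-d}$, so its Cameron–Martin space is $H^{d/2}$. The field $X-X_t$ is independent of $\mathcal F_t$, has the law of $X(2^t\cdot)$, and has range of dependence $2^{-t}/100$. By (G1), its law on bounded sets is equivalent to that of $X$.

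Let $\mathcal D_n$ be the set of dyadic cubes of side $2^{-n}$. A cube $Q$ has center $x_Q$ and generation $n_Q$. We write $w_Q=w_{n_Q}(x_Q)$, and similarly for other functions of $(n,x)$. We fix a smooth partition of unity $\pi_Q=\pi(2^n(\cdot-x_Q))$, $Q\in\mathcal D_n$, with $\pi$ supported in $(-1,1)^d$.

For a large integer $K$, the oscillation of $X_n$ near $Q\in\mathcal D_n$ is measured by
$$h_Q=\sum_{1\le|j|\le K}2^{-n|j|}\sup\big\{|\partial^jX_n(y)|:\ \mathrm{dist}(y,Q)\le d2^{-n}\big\}.$$
We set $h_n(x)=h_Q$ for $x\in Q$. We call $Q$ *$r$-good* if the same sum, with suprema over $Q$ only, is at most $r$. We have
$$h_{n+1}(x)\le\tfrac12h_n(x)+G_n(x),\qquad|X_{n+1}(x)-X_n(x)|\le G_n(x),\tag{2.3}$$
where $G_n(x)$ depends only on the layer $X_{n+1}-X_n$ and has all exponential moments, uniformly in $n$ and $x$.

Now let $\Phi$ be a Weyl field. The event that $\Phi$ has order at most $K_0$ on the unit ball is invariant under smooth shifts. By (G2) it has probability one for some $K_0$, and by (T) the same holds on every ball. We take $K>K_0+2d$. Define
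$$\Theta_{n,x}(\varphi)=2^{n(d+\alpha^2/2)}\,\Phi_{X-X_n}\big(\varphi(2^n(\cdot-x))\big),\qquad Y_{n,x}=X_n(x+2^{-n}\cdot)-X_n(x).$$
The stationary random distribution $\Theta_{n,x}$ is independent of $\mathcal F_n$ and has the law of $\Theta_n:=\Theta_{n,0}$. The Weyl rule gives
$$\Phi\big(\varphi(2^n(\cdot-x))\big)=w_n(x)\,\Theta_{n,x}\big(\varphi e^{\alpha\cdot Y_{n,x}}\big).\tag{2.4}$$

Let $\|\Theta\|$ be the supremum of $|\Theta(\varphi)|$ over test functions supported in $B(0,4\sqrt d)$ with $\|\varphi\|_{C^K}\le1$. Fix $\varphi_0\ge0$ in $C_c^\infty(B(0,1))$ with integral $1$. For $z\in\mathbb C$, set
$$\psi_n(z)=\mathbb E\big[1\wedge|z|^2\|\Theta_n\|^2\big],\qquad m_n(z)=\mathbb E\,\tau(z\Theta_n(\varphi_0)),\qquad\psi=\psi_0,\quad m=m_0 .$$
We will often use that $\psi_n(\lambda z)\le(1\vee|\lambda|^2)\psi_n(z)$.

### 2.3 Many-to-one formula and useful estimates

We have $\mathbb E[2^{nd}|w_n(x)|^q]=2^{n\Lambda(q)}$, where
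$$\Lambda(q)=d-q\Big(d+\frac{|a|^2-|b|^2}2\Big)+\frac{q^2|a|^2}2 .$$
Let $p$ be the smallest positive zero of $\Lambda$, when there is one. Note that $\Lambda(1)=|b|^2/2$ and $\Lambda(2)=|a|^2+|b|^2-d$. When $a\neq0$, the product of the two zeros is $2d/|a|^2$. It follows that
$$\mathcal E=\{\alpha:\ p\text{ exists and }1\le p<2\},$$
that $p=1$ exactly for the real points of $\mathcal E$, and that $\gamma:=p|a|\le\sqrt{2d}$.

Assume that $p$ exists. Then $v_n=|w_n|^p$ is the weight $w_n$ associated with the real parameter $pa$. Put $u_n=-\ln v_n$, and
$$\ell(u)=1\ \text{ if }\gamma<\sqrt{2d},\qquad\ell(u)=u\ \text{ if }\gamma=\sqrt{2d}.$$

The many-to-one formula is the change of measure $d\mathbb P_x=2^{nd}v_n(x)\,d\mathbb P$ on $\mathcal F_n$. Under $\mathbb P_x$ the layers remain independent and (2.3) still holds. The sequence $u_n=u_n(x)$ is a Gaussian random walk with drift $(d-\gamma^2/2)\ln2\ge0$. For $\kappa>0$, $L\ge0$ and large $u$,
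$$\sum_n\mathbb E_x\big[e^{-\kappa(u_n+L)};\ u_j\ge-L\ \forall j\le n\big]\le C_\kappa,\tag{2.5}$$
$$\sum_n\mathbb E_x\big[e^{-(u-u_n)};\ -L\le u_j<u\ \forall j\le n\big]\le C_L/\ell(u).\tag{2.6}$$
For positive drift, both hold because the Green function of a unit interval is bounded. For zero drift, (2.5) is [Ai, Lemma B.2]. To get (2.6), apply (2.5) to the reflected walk after it first exceeds $u/2$. This happens before it goes below $-L$ with probability at most $C_L/u$. Earlier times contribute at most $C_Lu^2e^{-u/2}$.

For $u>0$, let $\mathcal L_u$ be the *stopping line* formed by the maximal dyadic cubes $Q\subset Q_0$ with $\sup_Qu_{n_Q}\ge u$. Let $\Omega_L$ be the event that $u_n\ge-L$ on $Q_0$ for all $n$. Let $\Omega_L^Q\in\mathcal F_{n_Q}$ be the event that, for every $j\le n_Q$, we have $u_j\ge-L$ on the ancestor of $Q$ of generation $j$.

**Lemma 2.1.** *We have $\mathbb P(\Omega_L^c)\le Ce^{-L}$. For every $A>0$ and large $u$,*
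$$\mathbb E\sum_{Q\in\mathcal L_u}\mathbf 1_{\Omega_L^Q}\,v_Q\,e^{A(h_Q+|u_Q-u|)}\le C_{A,L}/\ell(u).$$

*Proof.* By (2.3), for every level $y$,
$$\mathbb E_x\big[e^{Ah_{n+1}-|u_{n+1}-y|}\mid\mathcal F_n\big]\le Ce^{Ah_n/2-|u_n-y|}\le\big(\tfrac12e^{Ah_n}+C'\big)e^{-|u_n-y|}.$$
Multiply by the indicator in (2.5) or (2.6), sum over $n$, and use $h_0=0$. This shows that (2.5) with $\kappa=1$, and (2.6), remain true with an extra factor $e^{Ah_n}$.

Suppose that $x\in Q\in\mathcal L_u$, that $n=n_Q$, and that $\Omega_L^Q$ holds. Then $-L\le u_j(x)<u$ for $j<n$, and $u_n(x)\ge u-Ch_n(x)$. Hence $|u_{n-1}-u|$ and $|u_n-u|$ are at most $C(h_{n-1}+G_{n-1})$. Also $v_Q\le e^{Ch_Q}\int_Q2^{nd}v_n$. The expectation in the lemma is therefore at most
$$C\int_{Q_0}\sum_{n\ge1}\mathbb E_x\big[e^{A'(h_{n-1}+G_{n-1})-(u-u_{n-1})};\ -L\le u_j<u\ \forall j<n\big]dx\le C_{A,L}/\ell(u).$$

On $\Omega_L^c$ there is a maximal cube $Q$ with $\inf_Qu_{n_Q}<-L$. It satisfies $1\le e^{-L}e^{Ch_Q}\int_Q2^{n_Qd}v_{n_Q}$. The same computation at level $-L$, with (2.5), bounds the expected number of such cubes by $Ce^{-L}$. ∎

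### 2.4 Proof of Theorem 1.3

#### 2.4.1 Idea of the proof

By (2.4), $\Phi(f)$ is a weighted sum of almost independent variables. Since it is a function of $X$, resampling the fine scales hardly changes it. The terms must therefore be small in square sum, and the sum obeys a law of large numbers with truncated means. This forces scale covariance, and then a tail bound of exponent $p$, which decides the cases $p\ne1$. When $p=1$ the truncated means may diverge, and we use cubes on which all weights are comparable.

Here are the precise statements. In the three propositions, $\Phi$ is a Weyl field of charge $\alpha\neq0$, and $f$ is a test function supported in the interior of $Q_0$.

**Proposition 2.2.** *Each $\Theta_n$ has the law of $\Phi$. For every $A>0$, in probability,*
$$\int_{Q_0}2^{nd}e^{Ah_n}\psi(w_n)\,dx\to0,\qquad\int f\,2^{nd}m(w_n)\,dx\to\Phi(f).$$

**Proposition 2.3.** *If $p$ exists, then $\psi(z)=o\big(|z|^p\ell(\ln\frac1{|z|})\big)$ as $z\to0$.*

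**Proposition 2.4.** *Let $p=1$, and suppose that $e^u\psi(e^{-u})=o(\ell(u))$. Put $I(u)=e^um(e^{-u})$. There are variables $N_u(f)$, not depending on $\Phi$, such that $\Phi(f)-I(u)N_u(f)\to0$ in probability as $u\to\infty$.*

**Lemma 2.5.** *If $p$ exists, there are $r,c>0$ such that for all large $u$, with probability at least $c$,*
$$\sum\big\{v_Q:\ Q\in\mathcal L_u\text{ is $r$-good and }|u_Q-u|\le r\big\}\ge c/\ell(u).$$

#### 2.4.2 The proof

If $\alpha=0$, then $\Phi$ is deterministic by (G2), and constant by (T). So let $\alpha\ne0$ and $\Phi\neq0$. By (T), it suffices to consider test functions $f$ as above.

Since $\psi(z)\ge c(1\wedge|z|^2)$, Proposition 2.2 gives $\sup_{Q_0}|w_n|\to0$ in probability. If $a=0$, this means that $|b|^2<2d$. If $a\neq0$, recall that $\max_{Q_0}a\cdot X_n/(n\ln2)\to\sqrt{2d}\,|a|$ in probability [Ma]. This forces $\Lambda(\sqrt{2d}/|a|)\le0$. In both cases $p$ exists.

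*First case: $p<1$.* By Proposition 2.3,
$$|m(z)|\le\int_0^1\psi(Cz/s)\,ds=o\big(|z|^p\ell(\ln\tfrac1{|z|})\big).$$
The variables $\int_{Q_0}2^{nd}v_n\ell(u_n)$ are tight: they form the additive martingale if $\gamma<\sqrt{2d}$, and the derivative martingale [DRSV] if $\gamma=\sqrt{2d}$. Since $\sup_{Q_0}|w_n|\to0$, Proposition 2.2 gives $\Phi(f)=0$. This is a contradiction.

*Second case: $p=1$.* By Proposition 2.3, Proposition 2.4 applies to both $\Phi$ and $M^\alpha$. Thus $I(u)N_u(f)\to\Phi(f)$ and $I_M(u)N_u(f)\to M^\alpha(f)$, where $I_M$ is the function $I$ of the field $M^\alpha$. Choose $f$ such that $M^\alpha(f)\ne0$ with positive probability. Then the deterministic ratio $I(u)/I_M(u)$ converges to some $c\in\mathbb C$, and $\Phi=cM^\alpha$.

*Third case: $p>1$.* By Proposition 2.3, $\|\Phi\|$ is integrable. By (T), $\mathbb E\Phi$ is a constant $c_0$. Formula (2.4) gives $\mathbb E[\Phi(f)\mid\mathcal F_t]=c_0M_t(f)$. Hence $c_0\ne0$, the martingale $M_t(f)$ converges for every test function $f$, and $\Phi=c_0\lim M_t$. If $p<2$, the proof is complete.

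Suppose that $p\ge2$. Comparing $\psi(z)\ge c|z|^2$ with Proposition 2.3, we get $p=2$ and $\gamma=\sqrt{2d}$. This is a triple point, which we now exclude.

Take $f=1$ near $Q_0$. The convergent continuous martingale $M_t(f)$ has finite quadratic variation, so
$$\int_0^\infty\!\!\int\Big|\int f(x)\,2^{3dt/2}w_t(x)\rho(2^t(x-y))\,dx\Big|^2dy\,dt<\infty\quad\text{a.s.}$$
Take $r$ from Lemma 2.5. Choose $j$ such that, in an $r$-good cube $Q\in\mathcal D_n$, the function $\alpha\cdot X_n$ oscillates by at most $1/10$ on balls of radius $2^{-n-j}$. Let $E_Q$ be the event that $|\alpha\cdot(X_t-X_n)|\le1/10$ on $Q$ for all $t\in[n,n+j+1]$. It is independent of $\mathcal F_n$, and its probability is a positive constant.

On $E_Q$ the inner integral has no cancellation when $t\in[n+j,n+j+1]$ and $y$ is in the middle half of $Q$. This region therefore contributes at least $c|w_Q|^2=cv_Q$. Let $S_n$ be the sum of $v_Q$ over the $r$-good cubes of $\mathcal D_n$ in $Q_0$, and let $S_n'$ be the same sum with the factors $\mathbf 1_{E_Q}$. We have shown that $\sum S_n'<\infty$ a.s. Moreover $\mathbb E[1\wedge S_n'\mid\mathcal F_n]\ge c(1\wedge S_n)$. The conditional Borel–Cantelli lemma, applied along residue classes modulo $j+1$, gives $\sum S_n<\infty$ a.s.

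On the other hand, apply Lemma 2.5 to all large integers $u\le U$. Each cube is counted at most $2r+1$ times. The sum of $1/u$ over the successful levels is at most $C\ln U$ and has mean at least $c\ln U$. So $\sum S_n\ge c\ln U$ with probability bounded below. Letting $U\to\infty$ gives a contradiction. ∎

### 2.5 Proof of Theorem 1.2

The link with Weyl fields is the following lemma, proved in Section 5.

**Lemma 2.6.** *Let $d\le2$, and let $\Phi$ be a local field of charge $\alpha$. Let $f$ and $g$ be smooth and compactly supported, with $g$ taking values in $\mathbb R^N$. If $c_j\in\mathbb C$ and smooth functions $g_j$ satisfy $\sum_{j=1}^kc_je^{\alpha\cdot g_j}=0$ near $\operatorname{supp}f$, then*
$$\sum_{j=1}^kc_j\big(\Phi_{X+g_j+g}(f)-\Phi_{X+g_j}(f)\big)=0\quad\text{a.s.}$$

*The case $\alpha=0$.* By the lemma, $J(f,g)=\Phi_{X+g}(f)-\Phi_X(f)$ is invariant under smooth shifts. It is therefore deterministic, and so additive in $g$. By (G1) it is a separately continuous bilinear form. It is translation invariant, and it vanishes when $g$ is constant near $\operatorname{supp}f$. The kernel theorem gives $J(f,g)=\int f\sum_kP_k(\partial)g^k$ with $P_k(0)=0$. The field $\Phi-\sum_kP_k(\partial)X^k$ is then invariant under smooth shifts, hence constant.

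*The case $\alpha\ne0$.* Choose $g$ equal near $\operatorname{supp}f$ to a constant $c$ with $e^{\alpha\cdot c}\neq1$. By (C), the lemma becomes
$$\sum c_je^{\alpha\cdot g_j}=0\text{ near }\operatorname{supp}f\quad\Longrightarrow\quad\sum c_j\Phi_{X+g_j}(f)=0 .\tag{2.7}$$

Take a unit vector $\mathbf e$ with $\sigma=\alpha\cdot\mathbf e\ne0$. The map $(s_1,s_2)\mapsto e^{\sigma s_1}+ie^{\sigma s_2}-1-i$ is a local diffeomorphism from $\mathbb R^2$ to $\mathbb C$ at the origin. So every small test function is of the form $\varphi=e^{\alpha\cdot g_1}+ie^{\alpha\cdot g_2}-1-i$. Here $g_1,g_2$ vanish outside $\operatorname{supp}\varphi$ and depend continuously on $\varphi$. In particular, every test function is a finite sum $\varphi=\sum c_je^{\alpha\cdot g_j}$. We define
$$\mathcal M_f(\varphi)=\sum c_j\Phi_{X+g_j}(f).$$

By (2.7), this is well defined and bilinear, and it depends on $\varphi$ only near $\operatorname{supp}f$. It equals $\Phi(f)$ if $\varphi=1$ near $\operatorname{supp}f$. Replacing $X$ by $X+g$ amounts to replacing $\varphi$ by $\varphi e^{\alpha\cdot g}$. By (G1), $\mathcal M_f(\varphi)$ is separately continuous in probability. By the Banach–Steinhaus theorem it is jointly continuous on test functions with supports in a fixed compact set.

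Since $\mathcal M_f(\varphi)=0$ for disjoint supports, the definition extends to all smooth $f$. Let $e_\xi(x)=e^{i\xi\cdot x}$. By Minlos' theorem, $\varphi\mapsto\mathcal M_{e_\xi}(\varphi e_{-\xi})$ has a version that is a random distribution. It satisfies (L), (T) and the Weyl rule, so Theorem 1.3 applies to it.

If $\alpha\notin\mathcal E$, all these fields vanish. Expanding a periodic extension of $f$ in a Fourier series gives $\Phi(f)=0$.

If $\alpha\in\mathcal E$, there are constants $c(\xi)$ with $\mathcal M_{e_\xi}(\varphi e_{-\xi})=c(\xi)M^\alpha(\varphi)$. Fix $\varphi$ such that $M^\alpha(\varphi)$ is not a.s. zero. Joint continuity then shows that $c(\xi)$ grows at most polynomially. For smooth periodic $f$, Fourier expansion gives
$$\mathcal M_f(\varphi)=M^\alpha\big(\varphi\cdot c(-i\partial)f\big).$$

Note that $M^\alpha(\varphi)=0$ a.s. only if $\varphi=0$. Indeed, the Weyl rule would make $M^\alpha$ vanish on $\{\varphi\ne0\}$, and hence everywhere by (T). Therefore $c(-i\partial)$ does not enlarge the supports of periodic functions. Its kernel on each torus is supported at the origin, so $c$ agrees with a polynomial on each lattice $2^{-k}\mathbb Z^d$. These lattices are nested, so the polynomial is the same for all $k$. Taking $\varphi=1$ near $\operatorname{supp}f$ and a large period, we obtain $\Phi=P(\partial)M^\alpha$. ∎

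### 2.6 Proof of the corollaries

In Corollary 1.4, properties (L), (T) and (C) pass to the limit, because convergence in probability is preserved under equivalent laws.

We turn to Corollary 1.5. An area form of charge $0$ must be $\sum P_k(\partial)X^k$ with each $P_k$ homogeneous of degree $2$, so it is exact. For $\alpha\ne0$, Proposition 1.1 shows that $P(\partial)M^\alpha\neq0$ is an area form if and only if $P$ is homogeneous of a degree $k$ with $k+\alpha\cdot\mathbf Q-\alpha^2/2=2$. It is non-exact if and only if $k=0$. In that case the equation reads
$$|b|^2=|a|^2-2a\cdot\mathbf Q+4,\qquad b\cdot(a-\mathbf Q)=0 .$$

On $\mathcal E$ we have $|b|\le2-|a|$, so $a\cdot\mathbf Q\ge2|a|$. Also $a\ne0$, since otherwise $|b|=2$. Hence $|\mathbf Q|\ge2$.

If $|\mathbf Q|=2$, equality holds throughout. Then $a$ is a positive multiple of $\mathbf Q$ and $|a|+|b|=2$. Membership of $\mathcal E$ means $|b|<1$, and the second equation means $b\perp\mathbf Q$. If $N=1$ and $\mathbf Q\ge2$, the solutions are $\mathbf Q\pm\sqrt{\mathbf Q^2-4}$, and only the smaller one lies in $\mathcal E$. ∎

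## 3 A Weyl field is a limit of truncated means

In this section $\Phi$ is a Weyl field of charge $\alpha\neq0$. We prove Proposition 2.2.

### 3.1 Two lemmas on truncated means

**Lemma 3.1.** *For $\varphi$ supported in $B(0,2\sqrt d)$,*
$$\Big|\mathbb E\,\tau(z\Theta_n(\varphi))-m_n(z)\int\varphi\Big|\le C(1+\|\varphi\|_{C^K})^2\psi_n(z).\tag{3.1}$$
*Moreover $\psi_{n+1}\le C\psi_n$, and*
$$|m_n(\lambda z)-\lambda m_n(z)|\le C(1+|\lambda|)^2\psi_n(z),\qquad|m_n(z)-m_{n+1}(z)|\le C\psi_{n+1}(z).\tag{3.2}$$

*Proof.* The functional $T(\varphi)=\mathbb E[z\Theta_n(\varphi);\,|z|\|\Theta_n\|\le1]$ is linear. It differs from $\mathbb E\,\tau(z\Theta_n(\varphi))$ by at most $(1+\|\varphi\|_{C^K}^2)\psi_n(z)$, and the latter quantity is translation invariant. Write $\varphi*\varphi_0$ first as an average of translates of $\varphi$, then as an integral of translates of $\varphi_0$. This shows that $T(\varphi*\varphi_0)$ is close to both $T(\varphi)$ and $T(\varphi_0)\int\varphi$, with the error stated in (3.1). Taking $\varphi=\lambda\varphi_0$ gives the first part of (3.2).

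Let $\Delta(y)=(X_{n+1}-X_n)(2^{-n-1}y)$, which is independent of $\Theta_{n+1}$. We have
$$\Theta_n(\varphi)=\Theta_{n+1}(\tilde\varphi),\qquad\tilde\varphi=2^{-d-\alpha^2/2}\varphi(\cdot/2)e^{\alpha\cdot\Delta},\qquad\mathbb E\int\tilde\varphi=\int\varphi .$$
Applying (3.1) conditionally on $\Delta$ gives the second part of (3.2). Finally $\|\Theta_{n+1}\|\le R\|\Theta_n\|$, where $R$ is a function of $\Delta$ whose law does not depend on $n$. Restricting to an event $\{R\le C\}$ of positive probability gives $\psi_{n+1}\le C\psi_n$. ∎

**Lemma 3.2.** *Let $\zeta$ be an $\mathcal F_n$-measurable test function with $|\partial^j\zeta|\le C2^{n|j|}$ for $|j|\le K$. Let $S$ be the union of the cubes $Q\in\mathcal D_n$ with $\zeta\pi_Q\ne0$. For a suitable constant $A$, put $\delta=\int_S2^{nd}e^{Ah_n}\psi_n(w_n)$. Then*
$$\Phi(\zeta)=\int\zeta\,2^{nd}m_n(w_n)+E_1+E_2+E_3,$$
*where*
$$\mathbb E[E_1\mid\mathcal F_n]=0,\qquad\mathbb E[|E_1|^2\mid\mathcal F_n]\le C\delta,\qquad|E_2|\le C\delta,\qquad\mathbb P(E_3\neq0\mid\mathcal F_n)\le C\delta .$$
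*The variable $E_1$ depends only on $\mathcal F_n$ and on the noise within distance $2\sqrt d\,2^{-n}$ of $S$.*

*Proof.* By (2.4), $\xi_Q:=\Phi(\zeta\pi_Q)=w_Q\Theta_{n,x_Q}(\varphi_Q)$, where $\varphi_Q$ is $\mathcal F_n$-measurable and $\|\varphi_Q\|_{C^K}\le Ce^{Ch_Q}$. Set
$$E_1=\sum_Q\big(\tau(\xi_Q)-\mathbb E[\tau(\xi_Q)\mid\mathcal F_n]\big),\qquad E_3=\sum_Q\big(\xi_Q-\tau(\xi_Q)\big).$$
Given $\mathcal F_n$, each $\xi_Q$ is independent of all but boundedly many others. Also $\mathbb E[1\wedge|\xi_Q|^2\mid\mathcal F_n]\le Ce^{Ch_Q}\psi_n(w_Q)$. This proves the claims on $E_1$ and $E_3$.

Next, $\int\varphi_Q=\int\zeta\pi_Q2^{nd}w_n/w_Q$, and $|w_n/w_Q|^{\pm1}\le e^{Ch_Q}$ on $\operatorname{supp}\pi_Q$. By (3.1) and (3.2),
$$\Big|\mathbb E[\tau(\xi_Q)\mid\mathcal F_n]-\int\zeta\pi_Q2^{nd}m_n(w_n)\Big|\le Ce^{Ch_Q}\psi_n(w_Q).$$
Summing over $Q$ bounds $E_2$. ∎

### 3.2 A lemma on resampling

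**Lemma 3.3.** *Let $F=\Phi(f_0)$, where $f_0=1$ near $Q_0$. Let $\mathcal L$ be either the set of cubes of $\mathcal D_n$ in $Q_0$, or a stopping line $\mathcal L_u$. Let $\mathcal L'$ be the set of $r$-good cubes of $\mathcal L$ of generation at least $n$. Then*
$$\mathbb E\Big[1\wedge\sum_{Q\in\mathcal L'}\psi_{n_Q}(w_Q)\ \Big|\ \mathcal F_n\Big]\le C_rV_n(F).$$

*Proof.* *Step 1: a perturbation inside a cube.* Let $B=[-\frac12,\frac12]^d$, and let $Z$ be the part of $X$ produced by the noise in $(0,\infty)\times\frac9{10}B$. It is supported in $B$ and equals $X$ on $\frac45B$. We claim that every $g\in H^d$ supported in $\frac12B$ has Cameron–Martin norm at most $C\|g\|_{H^d}$ for $Z$. We use a local reproducing formula in the spirit of [Ry].

Let $\kappa_j$ be the probability density proportional to $\int_j^{j+1}2^{sd}\rho(2^s\cdot)\,ds$. Put $r_0=g$ and $r_{j+1}=r_j-\kappa_j*r_j$. All the $r_j$ are supported in $\frac9{10}B$. Since $0\le1-\hat\kappa_j(\xi)\le1\wedge C2^{-j}|\xi|$, we have $\|r_j\|_2\le C2^{-jd}\|g\|_{H^d}$. So $g=\sum_j\kappa_j*r_j$. This function is produced by shifting the noise by a constant times $2^{sd/2}r_j(y)$ for $s\in(j,j+1]$. The squared norm of that shift is at most $C\sum_j2^{jd}\|r_j\|_2^2$, which proves the claim.

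Let $\Gamma$ be a stationary scalar Gaussian field with spectral density $(1+|\xi|^2)^{-K}$ and covariance $k_0$. Its paths are of class $C^{K_0}$ and locally in $H^d$. Let $\chi$ be a cutoff supported in $\frac12B$ and equal to $1$ near $0$. Put $U=\epsilon\chi\Gamma$, and take a unit vector $\mathbf e$ with $\sigma=\alpha\cdot\mathbf e\neq0$. For small $\epsilon$, (G3) gives $Z=Z^0+U\mathbf e$. The Weyl rule extends to the shifts $U\mathbf e$, by smooth approximation and (G1), because $\Phi$ has order $K_0$.

*Step 2: the effect of the perturbation.* Let $U'$ be an independent copy of $U$, and let $\|\cdot\|_*$ be the $H^{-K}$ norm. We claim that for every distribution $T$ of order at most $K_0$,
$$\mathbb E\big[1\wedge|T(e^{\sigma U}-e^{\sigma U'})|^2\big]\ge c\big(1\wedge\|\chi T\|_*^2\big),\qquad\mathbb E\|\chi e^{\sigma U}T\|_*^2\le C\|\chi T\|_*^2 .\tag{3.3}$$

Put $T_j=\chi^je^{\sigma^2\mathbb EU^2/2}\,T$ and $q_j=\langle\overline{T_j},k_0^j*T_j\rangle$. Since $2K>d$, the Fourier transform of $k_0^j$ is at most $C^j(1+|\xi|^2)^{-K}$. Hence $q_j\le C^j\|\chi T\|_*^2$ for $j\geq1$, and $q_1\ge c\|\chi T\|_*^2$.

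The $j$-th Wiener chaos component of $T(e^{\sigma U}-1)$ has second moment $|\sigma\epsilon|^{2j}q_j/j!$. By hypercontractivity, its $L^4$ norm is at most $3^{j/2}$ times its $L^2$ norm. So $T(e^{\sigma U}-e^{\sigma U'})$ has $L^2$ norm at least $c\|\chi T\|_*$ and $L^4$ norm at most $C\|\chi T\|_*$. The Paley–Zygmund inequality gives the first bound in (3.3). The second expectation is a constant times $\sum_{j\ge0}|\sigma\epsilon|^{2j}q_{j+1}/j!$, which gives the second bound.

*Step 3: resampling.* By monotone convergence, we may discard the cubes beyond some fixed generation. To a cube $Q$ associate the box $(n_Q,\infty)\times\frac9{10}Q$, where $\frac9{10}Q$ is concentric with $Q$. If a cube $P$ is not strictly contained in $Q$, then $X_{n_P}|_P$ does not depend on the noise in this box. So for every finite disjoint family $\mathcal K$, the event $\{\mathcal L'=\mathcal K\}$ depends only on the noise outside the boxes of $\mathcal K$.

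On this event, condition on the outside noise. In each box, decompose the field as in Step 1, after rescaling, and replace $U_Q$ by an independent copy $U_Q'$. This produces a variable $F'$ with the same law as $F$ given $\mathcal F_n$.

On $\frac34B$ we have $\Theta_{n_Q,x_Q}=e^{\sigma U_Q}\Theta_Q^0$, where $\Theta_Q^0$ is a function of $Z_Q^0$. Therefore
$$F-F'=\sum_{Q\in\mathcal K}D_Q,\qquad D_Q=w_Q\,(e^{\alpha\cdot Y_Q}\Theta_Q^0)\big(e^{\sigma U_Q}-e^{\sigma U_Q'}\big).$$
The $D_Q$ are conditionally independent and symmetric. On a good cube, multiplication by $e^{-\alpha\cdot Y_Q}$ has norm at most $C_r$ on the elements of $H^{-K}$ supported in $\frac12B$. We use the first bound in (3.3), then the second one with Jensen's inequality. With the outside noise still fixed, we get
$$\mathbb E[1\wedge|D_Q|^2]\ge c_r\,\mathbb E\big[1\wedge|w_Q|^2\|\chi\Theta_Q^0\|_*^2\big]\ge c_r\,\mathbb E\big[1\wedge|w_Q|^2\|\chi\Theta_{n_Q,x_Q}\|_*^2\big].$$
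The last quantity is at least $c_r\psi_{n_Q}(w_Q)$, by stationarity. Indeed, $\|\Theta\|$ is bounded by a constant times a finite sum of norms $\|\chi(\cdot-y)\Theta\|_*$. Now (2.1) and (2.2) conclude the proof. ∎

### 3.3 Proof of Proposition 2.2

Let $J_n=\int_{Q_0}2^{nd}e^{Ah_n}\psi_n(w_n)$. By (2.3) and $\psi_{n+1}\le C\psi_n$, there is an $r$ such that
$$\mathbb E[J_{n+1}\mid\mathcal F_n]\le C\int_{Q_0}2^{nd}e^{Ah_n/2}\psi_n(w_n)\le\tfrac12J_n+B_n .$$
Here $B_n$ is a constant times the sum of $\psi_n(w_Q)$ over the $r$-good cubes of $\mathcal D_n$ in $Q_0$. It is $\mathcal F_n$-measurable, so Lemma 3.3 gives $B_n\to0$ a.s. Iterating, for $\epsilon>0$,
$$\mathbb E\big[J_n;\ B_j\le\epsilon\text{ for }n_0\le j<n\mid\mathcal F_{n_0}\big]\le2^{n_0-n}J_{n_0}+2\epsilon .$$
Hence $J_n\to0$ in probability. By Lemma 3.2, $\Phi(f)=\lim\int f2^{nd}m_n(w_n)$.

Now consider the dilated field $\tilde\Phi_X(\varphi)=2^{d+\alpha^2/2}\Phi_{X(2\cdot)}(\varphi(2\cdot))$. It is a Weyl field of the same charge, and its functions $m_n,\psi_n$ are $m_{n+1},\psi_{n+1}$. Thus $\tilde\Phi(f)=\lim\int f2^{nd}m_{n+1}(w_n)$. By (3.2), the two approximations differ by at most $CJ_n$. So $\tilde\Phi=\Phi$, and every $\Theta_n$ has the law of $\Phi$. ∎

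## 4 The tail estimate

### 4.1 Proof of Proposition 2.4

Here $\alpha$ is real and $w_n=v_n=e^{-u_n}$. Put $\omega(y)=e^y\psi(e^{-y})$. Then $\omega(y)\le e^y$, and $\omega(y)=o(\ell(y))$ as $y\to+\infty$. By (3.2), $|I(y')-I(y)|\le C\omega(y)$ when $|y'-y|\le1$. Treating separately $|y-u|\le u/2$ and $|y-u|>u/2$, we find $\eta(u)\to0$ such that
$$\omega(y)+|I(y)-I(u)|\le\eta(u)\ell(u)(1+|y-u|)^3\qquad\text{for all }y\in\mathbb R.\tag{4.1}$$

The cubes of $\mathcal L_u$ have different sizes and interact through their boundaries, so we cut them into layers. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac14]$ and to $1$ on $[\frac12,\infty)$. Put
$$H_0=0,\qquad H_j(x)=\prod_{i=1}^d\vartheta(2^jx_i)\vartheta(2^j(1-x_i))\quad(j\ge1).$$
Let $\zeta_{Q,j}$ be the function $H_j-H_{j-1}$ transported from $Q_0$ to $Q$. Set $n(Q,j)=n_Q+j+j_0$, where $2^{j_0}>16\sqrt d$, and define
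$$N_Q(f)=\sum_{j\ge1}\int f\zeta_{Q,j}\,2^{n(Q,j)d}w_{n(Q,j)},\qquad N_u(f)=\sum_{Q\in\mathcal L_u}N_Q(f).$$
We have
$$\mathbb E[N_Q(1)\mid\mathcal F_{n_Q}]\le v_Qe^{Ch_Q},\tag{4.2}$$
so these series converge a.s. by Lemma 2.1.

*The layers.* Apply Lemma 3.2 to $f\zeta_{Q,j}$ at generation $n=n(Q,j)$. The corresponding set $S$ occupies a fraction at most $C2^{-j}$ of $Q$. By the choice of $j_0$, the term $E_1$ depends only on $\mathcal F_n$ and on the noise above $Q$. Since $m(w_n)=w_nI(u_n)$, the bound (4.1) gives
$$\Phi(f\zeta_{Q,j})=I(u)\int f\zeta_{Q,j}2^{nd}w_n+E_1+E_2+E_3 .$$
The errors satisfy the bounds of Lemma 3.2, with $\delta$ replaced by
$$\delta_{Q,j}=\eta(u)\ell(u)\int_S2^{nd}w_ne^{Ah_n}(1+|u_n-u|)^3 .$$
The many-to-one formula and (2.3) give
$$\mathbb E[\delta_{Q,j}\mid\mathcal F_{n_Q}]\le C\eta(u)\ell(u)\,j^32^{-j}\,v_Qe^{C(h_Q+|u_Q-u|)} .$$
By Lemma 2.1,
$$\mathbb E\sum_{Q\in\mathcal L_u}\mathbf 1_{\Omega_L^Q}\delta_{Q,j}\le C_L\eta(u)j^32^{-j}.\tag{4.3}$$

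For fixed $j$, the variables $\mathbf 1_{\{Q\in\mathcal L_u\}}\mathbf 1_{\Omega_L^Q}E_1$ attached to different cubes are orthogonal. Indeed, only disjoint cubes $Q,Q'$ matter. If $n_{Q'}\le n_Q$, condition on all the noise except that above $Q$ at scales beyond $n(Q,j)$. This fixes the term of $Q'$ and the indicators of $Q$, and leaves the term of $Q$ centered.

We now sum over $j$. For $E_1$ we use the triangle inequality in $L^2$, for $E_2$ the triangle inequality in $L^1$, and for $E_3$ a union bound. By (4.3) and $\mathbb P(\Omega_L^c)\le Ce^{-L}$, the total error over the pairs with $n(Q,j)\le T$ tends to $0$ in probability as $u\to\infty$, uniformly in $T$.

*The remainder.* Fix $u$, and let $f_T=f-\sum f\zeta_{Q,j}$, the sum being over the same pairs. It remains to show that $\Phi(f_T)\to0$ in probability as $T\to\infty$. By Lemma 3.2 at generation $T$ and Proposition 2.2, it suffices to show that $\int|f_T|\,2^{Td}w_T|I(u_T)|\to0$.

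On $\Omega_L$, a point $x$ with $f_T(x)\neq0$ is of one of two kinds. Either it lies within $C2^{-T}$ of the boundary of a cube of generation $\lfloor T/2\rfloor$, or $-L\le u_n(x)<u$ for all $n\le T/2$. Points of the first kind occupy a volume at most $C2^{-T/2}$. The second event has $\mathbb P_x$-probability exponentially small in $T$. By (4.1), $\mathbb E_x|I(u_T)|^2$ grows at most polynomially. The Cauchy–Schwarz inequality concludes the proof. ∎

### 4.2 Proof of Lemma 2.5

If $a=0$, then $\mathcal L_u$ is a single generation and $|u_Q-u|\le d\ln2$. The variables $h_Q$ are tight, so the claim follows from Markov's inequality.

Let $a\ne0$. We apply Proposition 2.4 to the positive chaos $M^{pa}$, whose weights are the $v_n$. If $\gamma<\sqrt{2d}$, this measure is integrable. If $\gamma=\sqrt{2d}$, it satisfies the tail bound (6.2) below. In both cases the hypothesis of Proposition 2.4 holds, and $0\le I(u)\le C\ell(u)$. Taking $0\le f\le1$, we find $c_1>0$ such that, for large $u$,
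$$\mathbb P\big(N_u(f)\ge c_1/\ell(u)\big)\ge c_1 .$$

Call $Q\in\mathcal L_u$ *regular* if $h_Q+|u_Q-u|\le r$. By (4.2) and Lemma 2.1, the other cubes contribute to $N_u(f)$, on $\Omega_L$, a mean of at most $C_Le^{-r}/\ell(u)$. Choose $L$ large and then $r$ large. With probability at least $c_1/2$, the regular cubes then contribute at least $c_1/(2\ell(u))$.

List the regular cubes by increasing generation, and keep them as long as the running sum of the $v_Q$ is at most $c/\ell(u)$. Whether $Q$ is kept is determined by $\mathcal F_{n_Q}$. By (4.2), the kept cubes contribute a mean of at most $C_rc/\ell(u)$. For small $c$, they contribute $c_1/(2\ell(u))$ with probability at most $c_1/4$. So with probability at least $c_1/4$ some regular cube is not kept, which proves the lemma. ∎

### 4.3 Proof of Proposition 2.3

For fixed $n$, the probability that $\mathcal L_u$ contains a cube of generation less than $n$ tends to $0$ as $u\to\infty$. By Lemma 3.3, the sum of $\psi(w_Q)$ over the $r$-good cubes of $\mathcal L_u$ therefore tends to $0$ in probability.

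By Lemma 2.5, with probability at least $c$, this sum has at least $ce^u/\ell(u)$ terms with $|u_Q-u|\le r$. Each of them is at least $c\psi(e^{-u/p})$. Hence the deterministic quantity $\psi(e^{-u/p})e^u/\ell(u)$ tends to $0$. ∎

## 5 Proof of Lemma 2.6

The terms $\Phi(f\pi_Q)$ need not be small here, since $\Phi$ may involve derivatives. We build a different local decomposition by resampling.

Fix $n$, and put $b_Q=\epsilon g\pi_Q$ for $Q\in\mathcal D_n$. Write $X-X_n=Z+Z'$, with $Z,Z'$ independent copies of $(X-X_n)/\sqrt2$. After rescaling, the $b_Q$ have bounded overlap and $H^d$ norm $O(\epsilon)$. For small $\epsilon$ independent of $n$, (G3) gives $Z=Z^0+\sum\xi_Qb_Q$, with independent standard Gaussian variables $\xi_Q$. Put $X^0=X_n+Z^0+Z'$ and, for a real vector $s=(s_Q)$,
$$F(s)=\Phi_{X^0+\sum s_Qb_Q}(f).$$
This is well defined by (G1). Adding $1/\epsilon$ to all coordinates of $s$ adds $g$ to the field.

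Split $\mathcal D_n$ into a bounded number of classes, such that cubes of one class are at distance at least $10d\,2^{-n}$. By (L), changing $s_Q$ changes $F$ by an increment that depends only on $X^0$ near $Q$ and on boundedly many neighbouring coordinates. Changing all the coordinates of one class changes $F$ by the sum of these increments.

*Step 1: Gaussian increments are small.* Let $D_Q$ be the increment of $F(\xi)$ when $\xi_Q$ is replaced by an independent copy. By (2.2), the sum of the $D_Q$ over one class tends to $0$ in probability as $n\to\infty$. Given $X^0$ and the coordinates outside the class, these variables are independent and symmetric. So (2.1) gives $\sum|D_Q|^2\to0$. Given $X^0$ alone they are still independent, so (2.1) also gives
$$\sum_Q\mathbb E[1\wedge|D_Q|^2\mid X^0]\to0\quad\text{in probability.}\tag{5.1}$$

*Step 2: a local decomposition of the shift.* Let $\eta_Q$ be independent and uniform on $[0,1]$. Move from $\xi$ to $\eta$, and then from $\eta$ to $\xi+1/\epsilon$, one class at a time. Let $A_Q(X^0)$ be the sum of the two increments at $Q$. It also depends on $\xi$ and $\eta$, and it vanishes unless $Q$ is within $C2^{-n}$ of $\operatorname{supp}f$. For every smooth $g'$,
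$$\Phi_{X+g'+g}(f)-\Phi_{X+g'}(f)=\sum_QA_Q(X^0+g').\tag{5.2}$$

The uniform law has a bounded density with respect to both $\mathcal N(0,1)$ and $\mathcal N(1/\epsilon,1)$. Each increment involves boundedly many coordinates. Hence, given $X^0$, the law of the first increment at $Q$ is at most $C$ times that of $D_Q$. The second increment is dominated in the same way, with $\Phi_{X+g}(f)$ in place of $\Phi_X(f)$. Estimate (5.1) holds for $\Phi_{X+g'}(f)$ and for $\Phi_{X+g'+g}(f)$. Therefore, for every smooth $g'$,
$$\sum_Q|A_Q(X^0+g')|^2\to0\quad\text{in probability.}\tag{5.3}$$

*Step 3: freezing $g'$.* Let $r_Q$ be the function $g'-g'(x_Q)$, smoothly cut off at scale $2^{-n}$ outside the region on which $A_Q$ depends. By (L) and (C),
$$A_Q(X^0+g')=e^{\alpha\cdot g'(x_Q)}B_Q',\qquad B_Q':=A_Q(X^0+r_Q).$$
Put $B_Q=A_Q(X^0)$, and condition on $\mathcal G=\sigma(X_n,Z^0,\xi,\eta)$. Within one class the $B_Q$ are then independent, and so are the $B_Q'$.

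Let $t_Q=\mathbb E[1\wedge|B_Q|^2\mid\mathcal G]$. By (5.3) and (2.1), $\sum t_Q\to0$, and the same holds for $B'$. So in the sums $\sum e^{\alpha\cdot g'(x_Q)}B_Q$ and $\sum e^{\alpha\cdot g'(x_Q)}B_Q'$ we may replace each variable by its conditional truncated mean. The error tends to $0$ in probability, by Chebyshev's inequality and a union bound.

The function $r_Q$ has Cameron–Martin norm $O(2^{-n})$ for $Z'$. By (G1) and the Cauchy–Schwarz inequality,
$$\sum_Q\big|\mathbb E[\tau(B_Q')-\tau(B_Q)\mid\mathcal G]\big|\le C2^{-n}\sum_Qt_Q^{1/2}\le C2^{n(d/2-1)}\Big(\sum_Qt_Q\Big)^{1/2}.$$
This tends to $0$ because $d\le2$. With (5.2), we conclude that
$$\Phi_{X+g'+g}(f)-\Phi_{X+g'}(f)-\sum_Qe^{\alpha\cdot g'(x_Q)}B_Q\to0\quad\text{in probability.}$$
The $B_Q$ do not depend on $g'$. Take $g'=g_j$, multiply by $c_j$ and sum over $j$. The sums over $Q$ cancel for large $n$, which proves the lemma. ∎

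## 6 Second moments and the construction of $M^\alpha$

We prove Proposition 1.1, using only Section 2.3. The truncated martingale argument is close to that of [La2]. Let $f$ be supported in $Q_0$.

*Convergence for $1<p<2$.* The layers have finite range, so
$$\mathbb E\big[|M_{n+1}(f)-M_n(f)|^2\mid\mathcal F_n\big]\le C\int|f|^2\,2^{nd}|w_n|^2 .\tag{6.1}$$
Summing over an orthonormal basis of $H_0^K(Q_0)$ gives the same bound for the dual norm, with $1$ in place of $|f|^2$.

Stop the martingale at the first $n$ for which $\inf_{Q_0}u_n<-L$. By the many-to-one formula and (2.5), the stopped martingale has second moment at most
$$C+C\sum_n\mathbb E_x\big[e^{-(2/p-1)u_n};\ u_j\ge-L\ \forall j\le n\big]\le Ce^{(2/p-1)L}.$$
Take $L=p\ln\lambda$. Lemma 2.1 and Doob's inequality give $\mathbb P(\sup_n\|M_n\|_{H^{-K}}>\lambda)\le C\lambda^{-p}$. So $M_t$ converges a.s. and in $L^1$, and its limit has mean Lebesgue measure.

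*Convergence for $p=1$.* If $|\alpha|<\sqrt{2d}$, then $M_t$ converges a.s. and in $L^1$ to a positive measure [Ka]. If $|\alpha|=\sqrt{2d}$, then a.s. $M_t\to0$ and $u_tM_t$ converges to a nonzero positive measure [DRSV].

In the critical case, the martingale $\int f2^{nd}w_n(u_n+L)$ starts from $L\int f$ and converges to $M^\alpha(f)$. Its increments satisfy (6.1) with an extra factor $1+(u_n+L)^2$ in the integrand. When it is stopped as above, (2.5) bounds its second moment by $Ce^L$. Taking $L=\ln\lambda$, we get
$$\mathbb P(|M^\alpha(f)|>\lambda)\le C/\lambda .\tag{6.2}$$

*The Weyl rule and locality.* An $L^2$ shift $\nu$ of the noise adds a function $g_t$ to $X_t$ and a function $g$ to $X$. Call $\nu$ *tame* if $g_t\to g$ locally in $C^\infty$. By the definition of $M^\alpha$, a tame shift multiplies it by $e^{\alpha\cdot g}$. In the critical case this uses $M_t\to0$.

Shifts that live on a bounded range of scales are tame. So is the shift of minimal norm that produces a given $g\in C_c^\infty$, because $g_t$ is then obtained from $g$ by a Fourier multiplier increasing to $1$.

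Let $\operatorname{supp}f\subset O$, and let $\nu$ be any shift with $g=0$ on $O$. Choose $\theta\in C_c^\infty(O)$ equal to $1$ near $\operatorname{supp}f$. Let $\nu_n$ be the restriction of $\nu$ to the scales $s\le n$, and let $\nu_n'$ be the minimal shift producing $\theta g_n$. Since $\theta g_n\to0$ in $H^{d/2}$, we have $\nu_n-\nu_n'\to\nu$. Each $\nu_n-\nu_n'$ is tame and leaves $M^\alpha(f)$ unchanged. By (G1), so does $\nu$. By (G2), $M^\alpha(f)$ is a function of $X|_O$.

This proves (L) and the Weyl rule, and (T) is clear from the construction. Finally, $M^\alpha$ equals $2^{-\alpha^2t/2}e^{\alpha\cdot X_t}$ times the chaos built from the scales $s>t$. Together with the Weyl rule, this gives the dilation formula for $r=2^t\ge1$, and hence for all $r>0$. ∎
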